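\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath, amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\centerline{\bf The existence of symplectic, complex and Einstein}
\centerline{\bf structures on $4$-manifolds is undecidable.}
\vskip 1truecm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.} We prove that no algorithm decides whether a closed smooth $4$-manifold admits a symplectic form. The same holds for complex structures and for Einstein metrics. The proof uses a computable sequence of homology $4$-spheres of positive scalar curvature. Each of them is either diffeomorphic to $S^4$ or has a fundamental group that is not virtually abelian, and no algorithm tells which.

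\section{Introduction} \label{intro}

In this paper we show that three basic existence problems of four-dimensional geometry have no algorithmic solution. Given a triangulation of a closed $4$-manifold, one cannot decide whether the manifold admits a symplectic form, whether it admits a complex structure, or whether it admits an Einstein metric. (In dimension four a PL triangulation determines a smooth manifold up to diffeomorphism, and we move freely between the two categories.) As far as we know, all three questions were open. The earlier work closest in spirit is due to Nabutovsky \cite{Nab}, who applied algorithmic unsolvability to Einstein structures in dimensions greater than four.

Recall that Markov \cite{Mar} found a closed $4$-manifold that no algorithm recognizes. The smallest examples in the literature are connected sums of copies of $S^2\times S^2$. In the smooth category Kegel, Li and Ren \cite{KLR} need nine copies, and they report that Gordon can do with eight. For two copies Burke \cite{Bur} proved that recognition is PSPACE-hard. These examples do not help with our questions. By a theorem of Taubes \cite{Tau} they are not symplectic, hence not complex, and we know of no Einstein metric on them. The rigidity theorems that we want to use concern $\CP^2$ and the K3 surface, where there is no room for additional summands $S^2\times S^2$. So we have to hide an unsolvable problem in a homology sphere, and the sphere has to be diffeomorphic to $S^4$ whenever the answer to the problem is positive. S.~Novikov found such spheres in dimensions at least five (see \cite{VKF}). The four-dimensional case is discussed as an open problem in \cite{KLR} and \cite{Bur}.

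Our starting point is an idea of Lishak \cite{Lis}. He takes a group that is normally generated by one element, and kills this element by a relator in which a complicated trivial word is hidden. Until the hidden word is recognized as trivial, the relator satisfies a small cancellation condition over a splitting of the group, and the quotient looks non-trivial. Applied to the Baumslag--Gersten group, this gives balanced presentations of the trivial group that are very hard to trivialize. (Bridson \cite{Bri} found such presentations independently, by another method.) Lishak and Nabutovsky \cite{LN} used these ideas to construct triangulations of $S^4$ whose distances grow faster than any tower of exponentials of fixed height.

It is natural to try the same with a group whose word problem is unsolvable. For the quotient to come from a homology sphere that is standard when the hidden word is trivial, this should be the group of a smooth $2$-knot in $S^4$. The difficulty is that an unsolvable word problem needs many relations, while adding a relation to a $4$-manifold by surgery raises its Euler characteristic. The existence of a $2$-knot group with unsolvable word problem was asked by Gonz\'alez-Acu\~na, Gordon and Simon \cite{GGS}.

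Our approach is to make one relation do the work of many. We use the torsion in the groups of Zeeman's twist-spun knots \cite{Zee}. Amalgamating $2$-knot groups along finite cyclic subgroups goes back to Gonz\'alez-Acu\~na and Montesinos \cite{GM}. That a single relation can act on several twist-spun summands with different periods is known from the work of Kanenobu on unknotting numbers (\cite{Kan}, see also \cite{JKRS}). The relations that we obtain are of a very special kind, but they suffice to imitate Mihailova's subgroups of a product of free groups \cite{Mih}.

\section{Main Results} \label{results}

In this section we state the results and construct the group on which they depend. All manifolds are smooth, connected and oriented. An algorithm receives a manifold as a PL triangulation. We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}y^{-1}xy$, and we say that $y$ {\it inverts} $x$ if $x^y=x^{-1}$.

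\begin{thm} \label{main}
There is no algorithm that decides whether a closed $4$-manifold admits

(1) a symplectic form;

(2) a complex structure;

(3) an Einstein metric.

\noindent Problems (1) and (2) remain unsolvable for manifolds that have the homology of $\CP^2$ and admit a metric of positive scalar curvature. Problem (3) remains unsolvable for manifolds that have the homology of the K3 surface.
\end{thm}

Fix a finitely presented group $P_0$ with unsolvable word problem. The manifolds for Theorem \ref{main} will be connected sums of $\CP^2$, or of the K3 surface, with the following homology spheres.

\begin{thm} \label{second}
There is an algorithm that assigns to each word $w$ in the generators of $P_0$ a homology $4$-sphere $X_w$ admitting a metric of positive scalar curvature, with the following properties. If $w=1$ in $P_0$, then $X_w$ is diffeomorphic to $S^4$. If $w\neq 1$ in $P_0$, then $\pi_1(X_w)$ is not virtually abelian.
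\end{thm}

We deduce Theorem \ref{main} from Theorem \ref{second} at the end of the paper. To outline the proof of Theorem \ref{second} we need a definition. Recall that an embedded circle in a $4$-manifold has two framings, and that freely homotopic circles are isotopic.

\begin{defn} \label{standard}
Let $G$ be a group and $\mu\in G$. The pair $(G,\mu)$ is {\it standard} if $G$ is the fundamental group of a closed $4$-manifold $N$ such that $N$ admits a metric of positive scalar curvature, and surgery on a circle representing $\mu$ gives a manifold diffeomorphic to $S^4$ for both framings.
\end{defn}

The complement of this circle is the complement of a $2$-knot with meridian $\mu$. In particular $\chi(N)=0$, and $H_1(N)$ is an infinite cyclic group generated by $\mu$.

We will find one standard pair whose group has unsolvable word problem. The manifold $X_w$ is obtained from the corresponding $N$ by surgery on a loop that contains a test word depending on $w$. If the test word is trivial, the loop is homotopic to the meridian. Otherwise the loop is a small cancellation relator.

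The main step is the construction of the group. It contains an involution $t$, an element $g$, and letters of order $3$ that are inverted by various powers of $g$. We are allowed to impose one relation $t^W=gt$, with $W$ arbitrary. Whatever $W$ is, this relation forces $gt$ to be an involution, so $t$ inverts $g$. We can then conjugate the relation by powers of $g$ and compare the results, and this separates the contributions of the individual letters to $W$. In this way we get one new relation for each letter.

Let $T=\langle g,h \mid ghg=hgh\rangle$ be the trefoil group, and let $\omega=(gh)^3$. The element $\omega$ is central in $T$, and $\langle g,\omega\rangle\cong\Z^2$.

\begin{defn} \label{tower}
A {\it tower} consists of letters $e_0,\dots,e_r$, words $y_j$ in $g,e_0,\dots,e_{j-1}$ (the {\it bases}), positive integers $d_j$, and, for $j\geq 1$, words $u_j$ in $g,t,e_0,\dots,e_{j-1}$. We require that $2d_j$ divides $d_{j+1}$, and that $g^{d_j}$ inverts $e_j$ in the group
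\begin{displaymath}
E=\langle T,e_0,\dots,e_r \mid e_j^3=1,\ e_j^{y_j}=e_j^{-1}\ (0\leq j\leq r)\rangle .
\end{displaymath}
For $j\geq 1$ put $\tau_j=t^{u_j}$, $q_j=g^{d_j/2}u_j$ and $p_j=q_je_jq_j^{-1}$. The {\it group of the tower} is
\begin{displaymath}
\Lambda=\langle E,t \mid t^2=1,\ t^W=gt\rangle, \qquad W=p_rp_{r-1}\cdots p_1\omega .
\end{displaymath}
\end{defn}

We will see that $\tau_j$ inverts $e_j$ in $\Lambda$. Now we describe the tower that we use. For an integer $n\geq 1$ put
\begin{displaymath}
z_i=g^{8\cdot 12^{i-1}}\quad (1\leq i\leq n+1), \qquad f=z_{n+1}, \qquad \tau=t^{e_0e_1}.
\end{displaymath}
Let $v_0,\dots,v_n$ be conjugates of $\tau$ by words in $f$ and $\tau$. They will be chosen, together with $n$, in Lemma \ref{word}. The letters of the tower are, in this order, $e_0,e_1,b_0,c_1,k_1,\dots,c_n,k_n$. For $i\geq 1$ we write $b_i=k_i^{c_i}$. The remaining data are as follows.
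\begin{displaymath}
\begin{array}{c|c|c|c}
\text{letter } e_j & \text{base } y_j & g^{d_j} & \tau_j\\ \hline
e_0 & g^5 & g^5 & \\
e_1 & g^{14} & g^{70} & t^{e_0}\\
b_0 & g^4 & g^{140} & v_0\\
c_i & z_ib_{i-1} & z_i^{105} & v_i\\
k_i & (z_ib_{i-1})^2c_i & z_i^{210} & \tau
\end{array}
\end{displaymath}

\begin{rem} \label{periods}
We check that this is a tower. The letter $b_0$ commutes with $z_1=g^8$. Suppose that $b_{i-1}$ commutes with $z_i$. Since $b_{i-1}^3=1$, the cube of the base of $c_i$ is $z_i^3$, so $z_i^3$ inverts $c_i$. The letter $c_i$ commutes with the square of its base, so the cube of the base of $k_i$ is $z_i^6$, and $z_i^6$ inverts $k_i$. Therefore $z_{i+1}=z_i^{12}$ commutes with $c_i$, $k_i$ and $b_i$, which completes the induction. Each entry of the third column is thus an odd power of the corresponding base. The exponents $5,70,140,840,1680,10080,\dots$ satisfy the divisibility condition. Note also that $f$ commutes with all $b_i$, $c_i$ and $k_i$.
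\end{rem}

\section{Proofs} \label{proofs}

We begin with the topology. We use the theorem of Gromov--Lawson \cite{GL} and Schoen--Yau \cite{SY} that the existence of a metric of positive scalar curvature is preserved by surgeries of codimension at least three. In dimension four these include connected sums and surgeries on circles.

\begin{lem} \label{glue}
Let $(G,\mu)$ and $(G',\mu')$ be standard pairs. Suppose that the projection $G*G'\to G'$ sends an element $\rho$ to $\mu'^{\pm 1}$. Then the pair $((G*G')/\ncl{\rho},\mu)$ is standard.
\end{lem}

\begin{proof}
Let $N$ and $N'$ be the two manifolds. In $N\#N'$ take a circle $C\subset N$ representing $\mu$, and a disjoint circle $C_\rho$ representing $\rho$. Let $N''$ be obtained by surgery on $C_\rho$ with any framing. It has the required fundamental group and admits a metric of positive scalar curvature.

To identify the result of a surgery on $C\subset N''$, we do the two surgeries in the other order. With either framing, surgery on $C$ turns $N\#N'$ into $S^4\#N'\cong N'$. There $C_\rho$ represents the image of $\rho$ in $G'$, so it is isotopic to a circle representing $\mu'$. Hence the second surgery gives $S^4$.
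\end{proof}

\begin{lem} \label{blocks}
The following pairs are standard:

(1) $(T,g)$;

(2) $(G_2,\mu)$, where $G_2=\langle \mu,e \mid e^3=1,\ e^\mu=e^{-1}\rangle$;

(3) a pair $(G_3,\mu)$ in which $\mu^3$ is central and the commutator subgroup is the quaternion group of order $8$;

(4) $(E,g)$, for every tower.
\end{lem}

\begin{proof}
The manifold $S^1\times S^3$ shows that $(\Z,1)$ is standard. Setting $g=1$ in $ghg(hgh)^{-1}$ gives $h^{-1}$, so (1) follows from Lemma \ref{glue}.

For $k=2,3$ let $N$ be obtained from $S^4$ by surgery on the $k$-twist-spun trefoil. By Zeeman \cite{Zee}, $N$ is the mapping torus of a generating deck transformation of the $k$-fold cyclic cover of $S^3$ branched along the trefoil, and the $k$-th power of the meridian is central. The fundamental group of this cover is $\Z/3$ for $k=2$, where the meridian acts by inversion, and the quaternion group for $k=3$. The orbifold $S^3$ with cone angle $2\pi/k$ along the trefoil is spherical (see \cite{Dun}). So the deck transformation is an isometry of a round metric, and $N$ has a metric locally isometric to $S^3\times\mathbb{R}$. The two surgeries on the meridian give $S^4$ and the Gluck twist of $S^4$ along the knot. By Gordon \cite{Gor}, the Gluck twist along a twist-spun knot is diffeomorphic to $S^4$. This proves (2) and (3).

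For (4), start with $(T,g)$ and add the letters one at a time. To add $e_j$, apply Lemma \ref{glue} with $G'=G_2$ and $\rho=y_j^{-1}\mu$.
\end{proof}

Next we show what the relation $t^W=gt$ says.

\begin{lem} \label{unpack}
For every tower, in the presence of the relations of $E$ and of $t^2=1$, the relation $t^W=gt$ is equivalent to the relations
\begin{equation} \label{many}
(gt)^2=1, \qquad t^\omega=gt, \qquad e_j^{\tau_j}=e_j^{-1}\quad (1\leq j\leq r).
\end{equation}
\end{lem}

\begin{proof}
The relation $t^W=gt$ implies $(gt)^2=1$. So in both directions we may assume that $t$ inverts $g$.

Fix $j\geq 1$ and put $s=g^{d_j}$. The elements $g,\omega,e_0,\dots,e_{j-1}$ commute with $s$, and $t$ inverts $s$. Therefore every word in these elements and $t$ conjugates $s$ to $s^{\pm1}$, and the conjugates of $t$ and of $gt$ by such words invert $s$. Put $\sigma=t^{q_j}$. Then $\sigma=(s^{-1}t)^{u_j}=s^{\pm1}\tau_j$. Since $s$ inverts $e_j$, the following three statements are equivalent: $\tau_j$ inverts $e_j$; $\sigma$ commutes with $e_j$; $t$ commutes with $p_j$. In particular (\ref{many}) implies $t^W=t^\omega=gt$.

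For the converse we use downward induction on $j$. Suppose that $t^{p_j\cdots p_1\omega}=gt$. Then $t^{p_j}$ is a conjugate of $gt$ by a word of the above kind, and so is $t^{p_jq_j}=\sigma^{e_j}$. Thus both $\sigma$ and $\sigma^{e_j}$ invert $s$, and their product commutes with $s$. This product is $e'^{-1}e_j$, where $e'=e_j^\sigma$. But $s$ inverts both $e_j$ and $e'$, so
\begin{displaymath}
e'^{-1}e_j=(e'^{-1}e_j)^s=e'e_j^{-1}.
\end{displaymath}
Hence $e_j^2=e'^2$, and $e_j=e'$ because the cubes of both are trivial. So $\tau_j$ inverts $e_j$, the element $t$ commutes with $p_j$, and $t^{p_{j-1}\cdots p_1\omega}=gt$. At the end of the induction we get $t^\omega=gt$.
\end{proof}

From now on $\Lambda$ is the group of the tower described in Section \ref{results}. Let $D=\langle g,t \mid t^2=(gt)^2=1\rangle$, and let
\begin{displaymath}
B=\langle D,e_0,e_1 \mid e_0^3=e_1^3=1,\ e_0^{g^5}=e_0^{-1},\ e_1^{g^{14}}=e_1^{\tau_1}=e_1^{-1}\rangle, \qquad \tau_1=t^{e_0}.
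\end{displaymath}
By Lemma \ref{unpack} there is a natural homomorphism $B\to\Lambda$, and through it $B$ acts on $\Lambda$ by conjugation. Let $\eps:B\to\{\pm1\}$ send $t$ to $-1$ and the other generators to $1$. The elements of its kernel are called {\it even}. Since $g^{140}$ commutes with $e_0$ and $e_1$,
\begin{equation} \label{sign}
x^\gamma=x^{\eps(\gamma)} \qquad \text{for all } x\in\langle g^{140}\rangle,\ \gamma\in B .
\end{equation}

Put $\Gamma=\langle f,\tau\rangle\leq B$. The conjugates of $\tau$ in $\Gamma$ are called {\it reflections}. For $p=5,7$ let $A_p=\langle \xi,a \mid \xi^p=a^2=1\rangle$. An element of $A_p$ is even or odd according to the number of letters $a$ in it. Let $\Pi\leq A_5\times A_7$ consist of the pairs whose entries have the same parity.

\begin{lem} \label{product}
The assignment $f\mapsto(\xi,\xi)$, $\tau\mapsto(a,a)$ defines a surjection $\pi:\Gamma\to\Pi$ with kernel $\langle f^{35}\rangle$. Every pair $(a^x,a^{x'})$, where $x\in A_5$ and $x'\in A_7$, is the image of a reflection.
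\end{lem}

\begin{proof}
Setting $e_1=g^{10}=1$, or $e_0=g^{28}=1$, maps $B$ onto the amalgams
\begin{displaymath}
(D/\langle g^{10}\rangle) *_{\langle g^5\rangle} (\langle e_0\rangle\rtimes\langle g^5\rangle), \qquad
(D/\langle g^{28}\rangle) *_{\langle g^{14},t\rangle} (\langle e_1\rangle\rtimes\langle g^{14},t\rangle).
\end{displaymath}
In the first one $f$ has order $5$ and $\tau=e_0^{-1}te_0$. In the second one $f$ has order $7$ and $\tau=te_1^{-1}$. In both cases an alternating product of $\tau$ and non-trivial powers of $f$ is a reduced word in the amalgam. So the images of $\Gamma$ are $A_5$ and $A_7$, and $\pi$ is well defined.

We claim that $H_5=\langle f^7,(f^7)^\tau\rangle$ commutes with $H_7=\langle f^5,(f^5)^\tau\rangle$. The element $f^5$ commutes with $e_0$, so $\tau_1$ inverts it. Hence $\tau_1$ normalizes $J=\langle f^5,e_1\rangle$, and so does $\tau=\tau_1e_1^{-1}$. Therefore $H_7\leq J$. The element $f^7$ is a power of $g^{28}$, so it centralizes $J$, and then so does $(f^7)^\tau$. This proves the claim.

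The subgroup of even elements of $\Gamma$ is $\langle f,f^\tau\rangle=H_5H_7$. By (\ref{sign}) the subgroup $\langle f^{35}\rangle$ is normal, and by the claim $H_5H_7/\langle f^{35}\rangle$ is a quotient of $(\Z/5*\Z/5)\times(\Z/7*\Z/7)$. The composition of this quotient map with $\pi$ is an isomorphism onto the product of the even subgroups of $A_5$ and $A_7$. Since $\pi$ preserves parity, the first statement follows. For the second one we may assume that $x$ and $x'$ are even, because $a^{ax}=a^x$. Then $(x,x')\in\Pi$.
\end{proof}

The next two lemmas bound the centralizer of $b_n$ in $\Gamma$ from below and from above. In both we use the following decomposition. For $1\leq i\leq n$ the element $f$ is a power of $z_i$ with exponent prime to $35$. Therefore
\begin{equation} \label{split}
z_i=f^\lambda z' \qquad \text{for some } \lambda\in\Z \text{ and } z'\in\langle z_i^{35}\rangle\leq\langle g^{140}\rangle .
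\end{equation}

\begin{lem} \label{lower}
Let $x$ be the product of a subsequence of $v_2,\dots,v_n$. Then $(v_0v_1)^x$ commutes with $b_n$ in $\Lambda$.
\end{lem}

\begin{proof}
Let $S_i$ be the subgroup of those $\gamma\in\Gamma$ for which $b_i^\gamma=b_i^{\eps(\gamma)}$ in $\Lambda$. By Lemma \ref{unpack}, $v_0\in S_0$. We will show that every even element of $\langle S_{i-1},v_i\rangle$ commutes with $b_i$, and so lies in $S_i$. Then $v_0v_1\in S_1$, and with each even $\gamma\in S_{i-1}$ the group $S_i$ contains both $\gamma$ and $\gamma^{v_i}$. The lemma follows by induction.

Write $b,c,k$ for $b_{i-1},c_i,k_i$, and put $\zeta=z'b$, with $z'$ as in (\ref{split}). Since $z'$ commutes with $b$, (\ref{sign}) gives $\zeta^\gamma=\zeta^{\eps(\gamma)}$ for $\gamma\in S_{i-1}$. The base of $c$ is $f^\lambda\zeta$, the base of $k$ is $f^{2\lambda}\zeta^2c$, and $f$ commutes with $\zeta$, $c$ and $k$. Therefore $\zeta^2$ commutes with $c$, and $\zeta^2c$ inverts $k$. It follows that
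\begin{displaymath}
k^{c^j}=(k^{-1})^{\zeta^{-2j}} \qquad (j=\pm1).
\end{displaymath}
By Lemma \ref{unpack}, $\tau$ inverts $k$, so $k^\gamma=k^{\eps(\gamma)}$ for all $\gamma\in\Gamma$. Hence every $\gamma\in S_{i-1}$ satisfies
\begin{equation} \label{swap}
(k^{c^j})^\gamma=\big(k^{c^{j\eps(\gamma)}}\big)^{\eps(\gamma)} \qquad (j=\pm1).
\end{equation}
The reflection $v_i$ inverts both $c$ and $k$, so it satisfies (\ref{swap}) as well. The elements of $\Gamma$ that satisfy (\ref{swap}) form a subgroup, and the even ones commute with $k^c=b_i$.
\end{proof}

\begin{lem} \label{upper}
Let $M=\langle f,v_0,\dots,v_n\rangle\leq\Gamma$. If $\gamma\in\Gamma$ commutes with $b_n$ in $\Lambda$, then $\gamma\in M$. Moreover, $t\neq 1$ in $\Lambda$.
\end{lem}

\begin{proof}
We will map $\Lambda$ to an overgroup of $B$ in which these statements can be checked. Killing $e_0$ and $e_1$ defines a retraction $\delta:B\to D$, and $\delta(\Gamma)=\delta(M)=\langle f,t\rangle$. In particular $\Gamma\cap\langle g\rangle=\langle f\rangle$. By (\ref{sign}), if $Z\leq\langle g^{140}\rangle$, then $ZM$ is a subgroup, and
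\begin{equation} \label{meet}
ZM\cap\Gamma=(Z\cap\Gamma)M=M .
\end{equation}

We enlarge $B$ by repeating the following operation. Let $G\geq B$ be a group to which $\delta$ has been extended, and let $H\leq G$ satisfy $\delta(H)=\langle g^l,t\rangle$, where $f$ is an even power of $g^l$. Let $\chi:H\to\{\pm1\}$ be the composition of $\delta$ with the character sending $g^l$ and $t$ to $-1$. Note that $\chi=\eps$ on $H\cap\Gamma$. To {\it adjoin a letter $e$ along $H$} means to replace $G$ by its semidirect product with the $\mathbb{F}_3G$-module induced from $\chi$, where $e$ is the distinguished generator of the module. Thus $e^x=e^{\chi(x)}$ for $x\in H$, and the conjugates of $e$ by representatives of the cosets $Hx$ form a basis of the module. We extend $\delta$ by sending the module to $1$.

Let $U$ be the $\mathbb{F}_3\Gamma$-module induced from the character $\eps$ of $M$, written additively, and let $\bar b$ be its distinguished generator. We adjoin the letters $b_0,c_1,k_1,\dots$ in turn, so that each is inverted by its base and by its involution from the table. Then Remark \ref{periods} applies to them. Let $V_i$ be the subgroup generated by the $\Gamma$-conjugates of $b_i$. It will lie in the module that was adjoined last, and we will maintain the following property:

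\smallskip
$(*)$ there is a $\Gamma$-equivariant homomorphism $\theta_i:V_i\to U$ with $\theta_i(b_i)=\bar b$.
\smallskip

Adjoin $b_0$ along $\langle g^{140}\rangle M$. This subgroup contains $v_0$. It also contains $g^4$, because $f$ is a power of $g^4$ with exponent prime to $35$. Its image under $\delta$ is $\langle g^4,t\rangle$. So $g^4$ and $v_0$ invert $b_0$, and $V_0\cong U$ by (\ref{meet}).

Now let $i\geq 1$. Write $b,c,k,z,V$ for $b_{i-1},c_i,k_i,z_i,V_{i-1}$, and put $Z=\langle z^{35}\rangle$. The group $Z$ commutes with $b$ and is normalized by $\Gamma$, so it centralizes $V$. Adjoin $c$ along the subgroup $VZM$. By (\ref{split}) this subgroup contains $zb$, and its image under $\delta$ is $\langle z,t\rangle$. So $zb$ and $v_i$ invert $c$. Since $V\cap B=1$, (\ref{meet}) gives $VZM\cap\Gamma=M$. Therefore the subgroup $V'$ generated by the $\Gamma$-conjugates of $c$ admits an equivariant isomorphism $\theta':V'\to U$ with $\theta'(c)=\bar b$.

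The groups $V$ and $\langle z^{70}\rangle$ commute with $c$ and are normalized by $\Gamma$, so they centralize $V'$. Hence $L=\langle z^{70}\rangle\times V\times V'$ is an abelian subgroup normalized by $\Gamma$, and $L\cap B=\langle z^{70}\rangle$. Let $\Theta:L\to U$ be the equivariant homomorphism that equals $0$, $\theta_{i-1}$ and $\theta'$ on the three factors. The base of $k$ is
\begin{displaymath}
y=f^{2\lambda}\cdot z'^2b^2c, \qquad \text{and} \qquad \Theta(z'^2b^2c)=3\bar b=0 .
\end{displaymath}
So the subgroup $H=\langle y,\Gamma\rangle$ is contained in $(\ker\Theta)\Gamma$. We have $\delta(H)=\langle z^2,t\rangle$. Adjoin $k$ along $H$. Then $y$ and $\tau$ invert $k$.

Suppose that $\gamma\in\Gamma$ conjugates $b_i=k^c$ to $b_i^{\pm1}$. Then $c\gamma c^{-1}\in H$. Write $c\gamma c^{-1}=x\gamma$, where $x=c\cdot\gamma c^{-1}\gamma^{-1}\in V'$. Since $x\gamma\in(\ker\Theta)\Gamma$ and $L\cap\Gamma\leq\ker\Theta$, we get $\Theta(x)=0$. But $\Theta$ is injective on $V'$, so $\gamma$ commutes with $c$. This means that $\gamma$ is an even element of $M$. Conversely, an even element of $M$ commutes with $c$ and $k$, and hence with $b_i$. It follows that $V_i$ is the permutation module on the cosets in $\Gamma$ of the even subgroup of $M$. This subgroup fixes $\bar b$, so $(*)$ holds for $i$.

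After $n$ steps we have a group $G\geq B$ in which the centralizer of $b_n$ in $\Gamma$ lies in $M$. The assignment $g\mapsto g$, $t\mapsto gt$ is an automorphism of $D$. Form the HNN extension of $G$ in which a stable letter $\omega$ induces this automorphism. There $\langle g,\omega\rangle\cong\Z^2$, and we amalgamate with $T$ along this subgroup. The resulting group contains $G$ and satisfies the relations of $E$, the relation $t^2=1$ and the relations (\ref{many}). By Lemma \ref{unpack} it receives a homomorphism from $\Lambda$ that preserves the generators. Both statements follow.
\end{proof}

Now we choose the reflections. The argument is a variant of Mihailova's construction \cite{Mih}.

\begin{lem} \label{word}
One can choose $n$ and $v_0,\dots,v_n$ so that the following holds. There is an algorithm that assigns to each word $w$ in the generators of $P_0$ a commutator $\eta_w$ of words in the generators of $\Lambda$, such that $\eta_w=1$ in $\Lambda$ if and only if $w=1$ in $P_0$.
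\end{lem}

\begin{proof}
Let $P=P_0*\langle x_1\rangle$, where $x_1$ has infinite order. Let $x_2,\dots,x_m$ be the products of $x_1$ with the generators of $P_0$. Then $P=F/\ncl{\rho_1,\dots,\rho_{m'}}$, where $F$ is free on $x_1,\dots,x_m$, and every $x_j$ has infinite order in $P$. Regard $w$ as an element of $F$, and put $w^*=[[w,x_1],x_1]$. If $w\neq1$ in $P_0$, then $w^*\neq1$ in $P$, by the normal form theorem for free products.

Let $R$ be the free product of $m+2$ groups of order two, with generators $a_1,\dots,a_{m+2}$. Put $o=a_{m+1}a_{m+2}$, and define $\varphi:F\to R$ by $\varphi(x_j)=o^{a_j}$. Let $Q$ be the quotient of $R$ by the relators $\varphi(\rho_i)$. Then $\varphi$ induces an embedding of $P$ in $Q$. Indeed, in $P*\langle a_{m+1},a_{m+2}\rangle$ the elements $o$ and $x_j$ generate a free group of rank two. For $j=1,\dots,m$ in turn, amalgamate along this free group with its split extension by an involution $a_j$ that interchanges $o$ and $x_j$. The result is a quotient of $Q$ that contains $P$.

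For $p=5,7$ we embed $R$ in $A_p$ so that the $a_j$ are conjugates of $a$ and $\langle\xi,R\rangle=\langle\xi\rangle*R$. The group $A_p$ acts on the $p$-regular tree, $\xi$ rotates the branches at a vertex, and each edge is flipped by a conjugate of $a$. Choose $m+2$ edges in one of these branches, all at the same distance from the vertex, and let the $a_j$ be the corresponding flips. The half-trees beyond these edges and the complement of the branch are disjoint, and the ping-pong lemma applies to them.

Thus $R\times R\leq A_5\times A_7$. Let $\Sigma$ be the finite set of all pairs
\begin{displaymath}
(a_j,a_j) \quad\text{and}\quad (a_j^{\varphi(\rho_i)},a_j).
\end{displaymath}
The set of $x\in R$ with $(x,1)\in\langle\Sigma\rangle$ is a normal subgroup of $R$, because $\langle\Sigma\rangle$ contains the diagonal. Each $\varphi(\rho_i)$ is central modulo this subgroup. Therefore $\langle\Sigma\rangle$ contains the finitely many pairs
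\begin{equation} \label{conj}
(a_j,a_j) \quad\text{and}\quad \big(a_j\varphi([\rho_i,x_l]),a_j\big) \qquad (1\leq j,l\leq m,\ 1\leq i\leq m').
\end{equation}
Write each of these as a product of elements of $\Sigma$, and concatenate the products into one sequence $\bar v_2,\dots,\bar v_n$. This defines $n$, and hence $f$ and $\Gamma$. Put $\bar v_0=(a_{m+1},a_{m+1})$ and $\bar v_1=(a_{m+2},a_{m+2})$. By Lemma \ref{product} there are reflections $v_i$ with $\pi(v_i)=\bar v_i$.

The pairs $(\varphi(x_j),1)$ lie in $\Pi$. Fix preimages of them in $\Gamma$, and let $\gamma_w$ be obtained by substituting these preimages into $w^*$. Then $\pi(\gamma_w)=(\varphi(w^*),1)$. Put $\eta_w=[b_n,\gamma_w]$.

Suppose that $w=1$ in $P_0$. Let $C$ be the subgroup of elements of $\Gamma$ that commute with $b_n$ in $\Lambda$. It contains $f$, and so it contains $\ker\pi$. By Lemma \ref{lower}, $\pi(C)$ contains the conjugates of $(o,o)$ by the pairs (\ref{conj}). These conjugates are
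\begin{displaymath}
(\varphi(x_j),\varphi(x_j)) \quad\text{and}\quad \big(\varphi(x_j^{[\rho_i,x_l]}),\varphi(x_j)\big).
\end{displaymath}
Hence $K=\{x\in F:(\varphi(x),1)\in\pi(C)\}$ is normal in $F$, and every $[\rho_i,x_l]$ is central modulo $K$. Since $w$ lies in the normal closure of the $\rho_i$, the element $[w,x_1]$ lies in the normal closure of the $[\rho_i,x_l]$. So it is central modulo $K$, and $w^*\in K$. Therefore $\gamma_w\in C$, that is, $\eta_w=1$.

Suppose that $w\neq1$ in $P_0$. Consider the homomorphism
\begin{displaymath}
(\langle\xi\rangle*R)\times(\langle\xi\rangle*R)\to Q\times Q
\end{displaymath}
that kills $\xi$ and is the quotient map on $R$ in each factor. It sends $(\xi,\xi)$ and $\Sigma$, and hence $\pi(M)$, into the diagonal. It does not send $(\varphi(w^*),1)$ into the diagonal, because $P$ embeds in $Q$. So $\gamma_w\notin M$, and $\eta_w\neq1$ by Lemma \ref{upper}.
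\end{proof}

It remains to define the killing relator. As in \cite{Lis}, the copies of the hidden word are separated by powers with distinct exponents, which mark the positions in the relator. Let $l_1,\dots,l_{14}$ be the numbers
\begin{gather*}
101,\ -102,\ -103,\ 104,\ 105,\ -106,\ -107,\\
108,\ 109,\ -110,\ -111,\ 112,\ -113,\ 114 .
\end{gather*}
Their sum is $1$, and the sum of their absolute values is $1505$. Put
\begin{displaymath}
\kappa(\nu,\eta)=\nu^{l_1}\eta\,\nu^{l_2}\eta\cdots\nu^{l_{14}}\eta .
\end{displaymath}

\begin{lem} \label{small}
Let $A$ be a group, let $\alpha\in A$ have order $3$, and let $\eta\in A\setminus\langle\alpha\rangle$. Then $A$ embeds in the quotient of $A*\langle\beta\mid\beta^2=1\rangle$ by the relator $\kappa=\kappa(\alpha^{-1}\beta,\eta)$.
\end{lem}

\begin{proof}
The factors of a free product embed in its quotient by a symmetrized set that satisfies $C'(\frac16)$ (\cite{LS}, Chapter V, Section 9). We verify this condition for the symmetrized set generated by $\kappa$.

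We have $(\alpha^{-1}\beta)^{-1}=\beta\alpha$. So the cyclically reduced form of $\kappa$ consists of $14$ runs separated by $14$ {\it special} syllables. The special syllables belong to $\langle\alpha\rangle\eta\langle\alpha\rangle$, and thus not to $\langle\alpha\rangle$. The $i$-th run consists of $|l_i|$ syllables $\beta$, separated by syllables $\alpha^{-1}$ if $l_i>0$ and by syllables $\alpha$ if $l_i<0$. The total length is $3010$, and each run has length at most $227$.

Let $p$ be a piece, that is, a common initial part of two distinct elements of the symmetrized set in semi-reduced form. The syllables of $p$ other than the first and the last are consecutive syllables of the cyclic word $\kappa$ or $\kappa^{-1}$. Suppose that two of them are special. Then they include a complete run together with the special syllables at its ends. The length of this run determines $i$. Since $\alpha\neq\alpha^{-1}$, its syllables determine whether we are reading $\kappa$ or $\kappa^{-1}$. So conjugation by the first syllable of $p$ turns both elements into the same cyclic permutation of $\kappa^{\pm1}$, and they are not distinct.

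Therefore the length of a piece is at most $2\cdot227+3=457$, which is less than $3010/6$.
\end{proof}

We are ready to prove Theorem \ref{second}.

\begin{proof}
Take the tower given by Lemma \ref{word}. Let $(G_3,\mu)$ be as in Lemma \ref{blocks}, and let $t$ denote the involution in its quaternion subgroup. The projection $G_3*E\to E$ sends $(gt)^{-1}t^W$ to $g^{-1}$. So by Lemmas \ref{glue} and \ref{blocks} the pair $(G,\mu)$ is standard, where
\begin{displaymath}
G=(G_3*E)/\ncl{(gt)^{-1}t^W}=G_3*_{\langle t\rangle}\Lambda .
\end{displaymath}
The right-hand side is an amalgam because $t\neq1$ in $\Lambda$ (Lemma \ref{upper}).

Take another copy of the trefoil group, written as $T'=\langle\alpha,\beta\mid\alpha^3=\beta^2\rangle$. Here $\alpha$ and $\beta$ correspond to $gh$ and $ghg$, so $\nu=\alpha^{-1}\beta$ corresponds to $g$. By Lemma \ref{glue} the pair $(G^*,\nu)$ is standard, where
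\begin{displaymath}
G^*=(T'*G)/\ncl{\alpha^{-1}\mu}.
\end{displaymath}
Let $N$ be the corresponding manifold. It does not depend on $w$. Define $X_w$ as the result of a surgery on $N$ along a circle representing $\kappa_w=\kappa(\nu,\eta_w)$, with either framing.

A triangulation of $X_w$ can be computed from $w$. Fix a triangulation of $N$ and edge loops representing the generators of $G^*$. A search through subdivisions finds a PL embedding of $S^1\times D^3$ whose core is homotopic to the loop $\kappa_w$, and we replace its image by $D^2\times S^2$.

The manifold $X_w$ admits a metric of positive scalar curvature, because $N$ does. Since $\eta_w$ is a commutator and $\sum l_i=1$, the loop $\kappa_w$ generates $H_1(N)$. So $H_1(X_w)=0$ and $\chi(X_w)=\chi(N)+2=2$, and $X_w$ is a homology sphere by Poincar\'e duality.

If $w=1$ in $P_0$, then $\eta_w=1$ and $\kappa_w=\nu$ in $G^*$. Hence $X_w$ is diffeomorphic to $S^4$.

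Suppose that $w\neq1$ in $P_0$. In $G_3/\langle\mu^3\rangle$ the element $t$ has order $2$ and $\mu$ has order $3$. Put $A=(G_3/\langle\mu^3\rangle)*_{\langle t\rangle}\Lambda$. The group $G^*$ maps onto $A*\langle\beta\mid\beta^2=1\rangle$, with $\alpha\mapsto\mu$. In $A$ we have $\Lambda\cap\langle\mu\rangle=1$, so $\eta_w\notin\langle\mu\rangle$. By Lemma \ref{small}, the group $\pi_1(X_w)=G^*/\ncl{\kappa_w}$ has a quotient that contains $\Lambda$. By Lemma \ref{word} the finitely presented group $\Lambda$ has unsolvable word problem, so it is not virtually abelian. Therefore $\pi_1(X_w)$ is not virtually abelian either.
\end{proof}

Finally we prove Theorem \ref{main}.

\begin{proof}
Consider $Y_w=\CP^2\#X_w$. It has the homology of $\CP^2$, and it admits a metric of positive scalar curvature. If $w=1$ in $P_0$, then $Y_w$ is diffeomorphic to $\CP^2$, so it admits a symplectic form and a complex structure.

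Conversely, suppose that $Y_w$ admits a symplectic form. Liu \cite{Liu} and Ohta--Ono \cite{OO} proved that a closed symplectic $4$-manifold that admits a metric of positive scalar curvature is diffeomorphic to a rational surface or to a blown-up ruled surface. Such a surface is simply connected if its first Betti number is zero. So $\pi_1(X_w)=1$, and $w=1$ in $P_0$. Suppose that $Y_w$ admits a complex structure. A compact complex surface with even first Betti number is K\"ahler (\cite{BHPV}, Chapter IV). So $Y_w$ is symplectic, and again $w=1$. An algorithm for (1) or for (2) would therefore solve the word problem in $P_0$.

For (3) let $Y'_w$ be the connected sum of the K3 surface and $X_w$. If $w=1$ in $P_0$, then $Y'_w$ admits a Ricci-flat metric by Yau's theorem \cite{Yau}. Conversely, suppose that $Y'_w$ admits an Einstein metric. Its Euler characteristic is $24$ and its signature is $\sigma=-16$, so $2\chi=3|\sigma|$. Hitchin \cite{Hit} proved that a closed oriented Einstein $4$-manifold satisfying this equality is either flat or covered by a K3 surface. In both cases its fundamental group is virtually abelian. Since $\pi_1(Y'_w)=\pi_1(X_w)$, we conclude that $w=1$ in $P_0$. So an algorithm for (3) would also solve the word problem in $P_0$.
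\end{proof}

The same argument applies to any property that some closed $4$-manifold $Y$ has, and that $Y\#X_w$ lacks for all $w\neq1$. Being diffeomorphic to a given $Y$ is such a property, by Grushko's theorem. On the other hand, in all our negative instances the fundamental group is infinite. The method says nothing about the three problems of Theorem \ref{main} for manifolds that are known in advance to be simply connected.

\end{document}
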